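\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\HH{{\mathcal{H}}}
\renewcommand\Im{{\operatorname{Im}}}
\renewcommand\Re{{\operatorname{Re}}}
\newcommand\tr{\operatorname{trace}}
\newcommand\Sine{\operatorname{Sine}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Universality under linear constraints]{Random matrices: Universality of eigenvalue spacings under arbitrary linear constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
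We show that the Gaudin--Mehta law for the eigenvalue spacings of GOE and GUE survives conditioning on any $n^2/\log^{C} n$ homogeneous linear constraints. This number is optimal up to the logarithm. More generally, the law holds for Gaussian matrices whose covariance is of order one outside such a set of directions, with no assumption of flatness or decay of correlations. It also holds for a uniformly random point of any isotropic polytope of matrices with at most $n^{2+c}$ facets, and for matrices with independent, continuously distributed coordinates of bounded variation density in an arbitrary orthonormal basis. The new ingredient is that a forbidden perturbation can usually be turned into a permitted one by adding a commutator, which the spectrum does not see.
\end{abstract}

\maketitle

\section{Introduction}

The spacings between the eigenvalues of a large random Hermitian matrix are expected to depend only on its symmetry class. For matrices with independent entries this was proved in a series of works, including the Four Moment Theorem of Tao and Vu \cite{TVbulk,TVedge} and the work of Erd\H{o}s, Schlein and Yau \cite{ESY}.

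This paper proves universality of the spacing distribution for matrices whose entries are tied together by a large number of linear equations or inequalities. The directions of these constraints are arbitrary.

\subsection{Universality with a non-degenerate covariance}

Let $\HH$ be the space of $n\times n$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices, with the inner product $\langle A,B\rangle=\tr(AB)$. We write $|A|$ for the Hilbert--Schmidt norm and $\|A\|$ for the operator norm. A standard Gaussian vector $G$ in $\HH$ is a GOE or GUE matrix, with $\|G\|$ of order $\sqrt n$. The eigenvalues of a matrix are $\lambda_1\le\dots\le\lambda_n$, and its gaps are $g_a:=\lambda_{a+1}-\lambda_a$.

The usual route to universality starts from matrices $M+\sqrt t\,G$, which have a Gaussian component in every direction of $\HH$ \cite{Joh,ESY,LSY}. Along this route, Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK}, Che \cite{Che}, and Erd\H{o}s, Kr\"uger and Schr\"oder \cite{EKS} treated correlated entries. They assume that correlations decay in the standard coordinates. For universality they also assume that the covariance is bounded below on $\HH$.

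Degenerate covariances have been handled when they have a specific form. Band matrices are one example. Another is the linearization of a polynomial in Wigner matrices, studied by Guionnet, Huang and Wang \cite{GHW}. Figalli and Guionnet \cite{FG} treated perturbative several-matrix models. For log-concave laws, the closest results we know concern the edge of sample covariance matrices with independent columns \cite{BX,CL}.

The bulk results above use a deterministic description of the density of states. No such description is available under general constraints, and the density can vary greatly across the spectrum. We therefore measure the gaps against each other. Let $\Sine_\beta$ be the bulk limit of GOE or GUE, normalized to have intensity $1/\pi$.

\begin{definition}[Universal spacings]\label{def:univ}
Let $F:(0,\infty)^k\to\R$ be bounded and continuous. Set
$$F_a:=F(g_{a+1}/g_a,\dots,g_{a+k}/g_a),$$
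with $F_a:=0$ if one of these gaps is zero or undefined. Let $F_\beta$ be the almost sure average of the same quantity over the points of $\Sine_\beta$. A random matrix $M=M_n$ has \emph{universal spacings} if, for every $k$ and $F$,
$$\E\Big|\frac1n\sum_a F_a-F_\beta\Big|=o(1).$$
\end{definition}

This includes the classical spacing law. Divide each gap by the mean of the $l$ consecutive gaps starting from it. As $n\to\infty$ and then $l\to\infty$, the empirical distribution of the resulting numbers converges in probability to the Gaudin--Mehta distribution.

\subsection{Universality under linear constraints}

We ask for a Gaussian component only along a subspace, which may be random. Write $P_H$ for the orthogonal projection onto a subspace $H\subset\HH$.

\begin{definition}[Corank]\label{def:corank}
Let $0<s\le1$. A random matrix $M$ has \emph{corank at most $k$ at scale $s$} if its law is within $o(1)$, in total variation, of the law of
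$$Z+\sqrt s\,P_HG'.$$
Here $G'$ is a standard Gaussian vector in $\HH$, the pair $(Z,H)$ is independent of $G'$, $Z$ is a random element of $\HH$, and $H$ is a random subspace of codimension at most $k$.
\end{definition}

A bound on the corank at one scale implies the same bound at all smaller scales, since part of the noise can be absorbed into $Z$. Our main result is the following.

\begin{theorem}[Universality for small corank]\label{main}
There are absolute constants $C_0,c_0>0$ with the following property. Let $\log n\le\Lambda\le n^{c_0}$, and let $M$ be a random element of $\HH$ such that
\begin{itemize}
\item[(i)] $\|M\|=O(\Lambda\sqrt n)$ asymptotically almost surely;
\item[(ii)] $M$ has corank at most $n^2/\log^{16}n$ at scale $1/\Lambda$;
\item[(iii)] $M$ has corank at most $n^2/\Lambda^{C_0}$ at scale $n^{-1/4}$.
\end{itemize}
Then $M$ has universal spacings.
\end{theorem}

One can take $C_0=1300$; we have not optimized the constants.

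The difficulty is that there are far more constraints than eigenvalues. If $u_a$ are the eigenvectors, the gap $g_a$ is governed by the direction $u_au_{a+1}^*+u_{a+1}u_a^*$. There are only $n-1$ such directions, and $H^\perp$ can be large enough to contain all of them.

The key observation is that adding a commutator $[A,M]$ to a perturbation does not change its first order effect on the spectrum. By duality, a direction can be corrected in this way to lie almost in $H$, unless it correlates with an element of $H^\perp$ that almost commutes with $M$. A counting argument shows that this obstruction affects few indices (Section \ref{trans-sec}). It follows that adding a full Gaussian matrix $\sqrt t\,G$ hardly expands the gaps (Section \ref{exp-sec}), and then that it hardly changes their statistics (Section \ref{main-sec}). This reduces the problem to $M+\sqrt t\,G$, which we treat in Section \ref{dbm-sec} with no regularity assumption on $M$.

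\subsection{Applications}

The first application removes all structural assumptions from the Gaussian case.

\begin{theorem}[Gaussian matrices]\label{gauss}
Let $\log n\le\Lambda\le n^{c_0}$. Let $M$ be a Gaussian vector in $\HH$ with $\|\E M\|\le\Lambda\sqrt n$. Suppose that its covariance operator has norm at most $\Lambda$, and has at most $n^2/\Lambda^{C_0}$ eigenvalues below $1/\Lambda$. Then $M$ has universal spacings.

In particular, GOE or GUE conditioned to lie in any subspace of codimension at most $n^2/\log^{C_0}n$ has universal spacings.
\end{theorem}

\begin{proof}
Let $H$ be spanned by the eigenvectors of the covariance with eigenvalue at least $1/\Lambda$. Then $M$ has the law of $Z+\Lambda^{-1/2}P_HG'$ with $Z$ Gaussian, which gives (ii) and (iii). Condition (i) follows from Gaussian comparison and concentration.
\end{proof}

\begin{remark}
The conclusion fails for $\delta n^2$ constraints, for any fixed $\delta>0$. That many constraints can make $\lfloor\delta n/2\rfloor$ rows vanish, which produces an eigenvalue of at least that multiplicity.
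\end{remark}

Linear inequalities can be treated as well.

\begin{theorem}[Polytopes]\label{poly}
There is an absolute constant $c>0$ with the following property. Let $K\subset\HH$ be a bounded convex polytope with non-empty interior and at most $n^{2+c}$ facets, and let $M$ be uniformly distributed in $K$. Suppose that $\|\E M\|\le n^{1/2+c}$ and that the eigenvalues of the covariance of $M$ lie in $[n^{-c},n^c]$. Then $M$ has universal spacings.
\end{theorem}

Every polytope has an affine image with mean zero and identity covariance, and the theorem applies to all such images. The entries of $M$ then need have no independence or symmetry, and the density of $M$ is discontinuous.

Finally, the standard basis plays no special role for Wigner matrices with continuous entries.

\begin{theorem}[Wigner matrices in an arbitrary basis]\label{basis}
Let $(B_j)$ be any orthonormal basis of $\HH$. Let $\zeta_j$ be independent real random variables of mean zero, whose densities have total variation $O(1)$. Suppose that $\P(|\zeta_j|\ge x^C)\le e^{-x}$ for all $x\ge C$, where $C$ is fixed. Then $\sum_j\zeta_jB_j$ has universal spacings.
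\end{theorem}

Theorems \ref{poly} and \ref{basis} are proved in Section \ref{app-sec}.

\begin{remark}
Our conclusions are averages over the spectrum. They say nothing about a prescribed index or energy, whereas the results of \cite{TVbulk,LSY,EKS} do. Some restriction of this kind is necessary, since the hypotheses allow outliers and a vanishing fraction of deterministic eigenvalues. We have not been able to decide whether Theorem \ref{poly} holds for every isotropic convex body.
\end{remark}

\subsection{Notation}

All asymptotic notation refers to $n\to\infty$. We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$. The constant $C$ may depend on fixed test functions and fixed spectral parameters. An event holds \emph{asymptotically almost surely} if its probability is $1-o(1)$, and \emph{with overwhelming probability} if its probability is $1-O(n^{-A})$ for every fixed $A$. We set $L:=\log n$, so that $L\le\Lambda$.

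We write $\mathcal U$ for the orthogonal group ($\beta=1$) or the unitary group ($\beta=2$), and $\mathcal A$ for its Lie algebra.

\section{General tools}\label{tools-sec}

We identify the sine process through its loop equations. A \emph{Nevanlinna function} is a holomorphic map $S$ from the upper half-plane to its closure, extended by $S(\bar w)=\overline{S(w)}$. It is \emph{particle-generated} if the measure in its integral representation is a locally finite sum of unit point masses; these are its poles. The integral representation shows that $|S(w)|\ll_w|S(i)|$, and likewise for the derivatives of $S$.

For a smooth function $\Phi$ of finitely many values $S(u)$, define $D_w\Phi$ by the chain rule and
$$D_wS(u):=\partial_u\frac{S(w)-S(u)}{w-u}.$$

\begin{theorem}[Characterization of the sine process]\label{BH}\cite[Theorem 1.5]{BH}
Let $S$ be a random particle-generated Nevanlinna function whose values have finite moments of all orders. Suppose that
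\begin{equation}\label{loop}
\E\Big[\Big(S(w)^2+1+\big(\tfrac2\beta-1\big)S'(w)\Big)\Phi+\tfrac2\beta D_w\Phi\Big]=0
\end{equation}
for every non-real $w$ and every finite product $\Phi=\prod_jS(w_j)$ with non-real $w_j$, including $\Phi=1$. Then the poles of $S$ form a $\Sine_\beta$ process.
\end{theorem}

We also use that $\Sine_\beta$ is simple, stationary and ergodic. This is classical for $\beta=1,2$; see \cite{AS} for a stronger statement.

\begin{theorem}[Minami estimate]\label{minami}\cite{APSSS}
Let $A\in\HH$ be deterministic, $t>0$ and $j\ge1$. The probability that an interval $I$ contains at least $j$ eigenvalues of $A+\sqrt t\,G$ is at most $(C|I|\sqrt{n/t})^j$, where $C$ is an absolute constant.
\end{theorem}

Until the end of Section \ref{exp-sec} we work with the model
\begin{equation}\label{model}
M_t:=Z+\sqrt s\,P_HG'+\sqrt t\,G,\qquad 0<s,t\le1.
\end{equation}
Here $G$, $G'$ and $(Z,H)$ are independent, and $\|Z\|=O(\Lambda\sqrt n)$ surely. Then $\|M_t\|=O(\Lambda\sqrt n)$ with overwhelming probability and in every $L^p$.

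Given $(Z,H)$, the matrix $M_t$ has a Gaussian density $e^{-U}$, where
\begin{equation}\label{U}
0\le\nabla^2U\le\min\Big(\frac1t,\ \frac{P_{H^\perp}}t+\frac1s\Big),
\qquad
\nabla U(M_t)=\frac{\E(G\mid M_t,Z,H)}{\sqrt t}.
\end{equation}
The bound on $\nabla^2U$ means that both operator inequalities hold.

Write $M_t=O\lambda O^*$, where $\lambda$ is the diagonal matrix of ordered eigenvalues and $O\in\mathcal U$ is uniform among the possible choices. Let $u_a$ be the columns of $O$. Given $(Z,H)$, the pair $(\lambda,O)$ has density proportional to
$$\prod_{a<c}|\lambda_a-\lambda_c|^\beta\, e^{-U(O\lambda O^*)}$$
with respect to Lebesgue measure and Haar measure. Hence $\lambda$ has density $\prod_{a<c}|\lambda_a-\lambda_c|^\beta e^{-f(\lambda)}$, where
$$v_a:=\partial_af=\E\big(u_a^*\nabla U\,u_a\mid\lambda\big)=t^{-1/2}\,\E(u_a^*Gu_a\mid\lambda).$$
We set
$$h_a:=\frac{v_{a+1}-v_a}{g_a},\qquad e_a:=\frac{u_au_{a+1}^*+u_{a+1}u_a^*}{\sqrt2}.$$

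The next lemma shows that $h_a/2$ is the rate at which the noise expands the gap $g_a$. The idea of reading the heat flow as a transport is used, for instance, by Kim and Milman \cite{KM}.

\begin{lemma}[Expansion rates]\label{rates}
The following statements hold.
\begin{itemize}
\item[(a)] If $F$ is a Lipschitz function of the gaps, then for almost every $t$,
$$\frac d{dt}\E F(M_t)=\frac12\,\E\sum_a\frac{\partial F}{\partial g_a}\,g_ah_a.$$
\item[(b)] We have $h_a=\E\big(\nabla^2U(e_a,e_a)-\langle\nabla U,e_a\rangle^2\mid\lambda\big)\le1/t$.
\item[(c)] If $X(\lambda)$ is a bounded Lipschitz vector field, then
$$\E\sum_av_aX_a=\E\Big[\sum_a\partial_aX_a+\beta\sum_{a<c}\frac{X_a-X_c}{\lambda_a-\lambda_c}\Big].$$
\item[(d)] We have $\E\sum_a|v_{a+1}-v_a|\le4\E\|M_t\|/t$.
\item[(e)] Let $\vartheta$ be a fixed smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For every $\gamma>0$,
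$$\E\sum_a\vartheta(g_a/\gamma)\,g_a|h_a|\ll\gamma\sum_a\E(h_a)_++\frac n\gamma.$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $d\lambda_a/dt=u_a^*Gu_a/(2\sqrt t)$.

For (b), differentiate along the flow $O\mapsto Oe^{\tau B}$, where $B_{a,a+1}=-B_{a+1,a}=1/\sqrt2$ and the other entries of $B$ vanish. The derivative of $M_t$ is $g_ae_a$, and the derivative of $e_a$ is $u_au_a^*-u_{a+1}u_{a+1}^*$. The flow preserves Haar measure. Integrating the derivative of $\langle\nabla U,e_a\rangle e^{-U}$ over $\mathcal U$ gives
$$g_a\,\E\big(\nabla^2U(e_a,e_a)\mid\lambda\big)+v_a-v_{a+1}=g_a\,\E\big(\langle\nabla U,e_a\rangle^2\mid\lambda\big).$$
This proves the identity, and the inequality follows from \eqref{U}.

Part (c) is integration by parts. There is no boundary term, because the density vanishes when two eigenvalues meet.

Applying (c) to $X=(-1,0,\dots,0,1)$ gives
\begin{equation}\label{telescope}
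\E\sum_ag_ah_a=\E(v_n-v_1)\ge0.
\end{equation}
Thus $\E\sum_ag_a|h_a|\le2\E\sum_ag_a(h_a)_+$, and (d) follows from (b).

For (e), put $\chi(g):=1-\vartheta(g/\gamma)$. Apply (c) with $X_{a+1}=-X_a=\chi(g_a)$ and all other components zero. Each eigenvalue $\lambda_c$ with $c\ne a,a+1$ contributes
$$-\frac{\beta\,\chi(g_a)\,g_a}{(\lambda_c-\lambda_a)(\lambda_c-\lambda_{a+1})}\le0.$$
Hence
$$\E\,\chi(g_a)g_ah_a\le\E\big[2\chi'(g_a)+2\beta\chi(g_a)/g_a\big]\ll1/\gamma.$$
Together with \eqref{telescope}, this gives $\E\sum_a\vartheta(g_a/\gamma)g_ah_a\ge-O(n/\gamma)$. Now use $|h_a|=2(h_a)_+-h_a$ and $\vartheta(g/\gamma)g\le2\gamma$.
\end{proof}

\section{Adding a small Gaussian matrix}\label{dbm-sec}

\begin{proposition}\label{dbm}
If $\Lambda^{40}/n\le t\le1$, then $M_t$ has universal spacings.
\end{proposition}

Results of this type, with stronger local conclusions, are known when the matrix being perturbed has a regular density of states \cite{Joh,LSY}. We use only the bound on its norm.

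Divide the eigenvalues by a large constant multiple of $\Lambda\sqrt n$, so that $\max_a|\lambda_a|\le1/2$ with overwhelming probability. This multiplies the $v_a$ by the same factor. In these units, which we keep throughout the section, Lemma \ref{rates}(d) gives
\begin{equation}\label{TV}
\E\sum_a|v_{a+1}-v_a|\ll\Lambda^2n/t\le n^2L^{-38}.
\end{equation}

\subsection{Choice of an energy and a scale}

Set
$$y:=L^{12}/n,\qquad b(E):=\sum_a\frac y{(\lambda_a-E)^2+y^2}.$$
Then $\int_\R b=\pi n$, $b\le n^2$ and $|b'|\le b/y$.

Fix a non-zero smooth function $\chi\ge0$ supported in $[0,1]$. Define $c_n$, which is comparable to $L$, by
$$c_n\int_0^\infty\chi(L(b/r-1))\,dr=b;$$
by scaling, $c_n$ does not depend on $b$. Let $\Q$ be the probability measure
$$d\Q:=\frac{c_n}{\pi n}\,\chi\big(L(b(E)/r-1)\big)\,d\P(\lambda)\,dE\,dr.$$
Thus $E$ is drawn from the smoothed spectral measure, and $r=(1+O(1/L))b(E)$.

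Put $x_a:=r(\lambda_a-E)$ and $Y:=ry$, and define
\begin{gather*}
S_0(w):=\sum_a\frac1{x_a-w},\qquad m:=S_0(iY),\\
S:=S_0-\Re\,m,\qquad B:=\sum_a(1+x_a^2)^{-1/2}.
\end{gather*}
Note that $\Im\,m=b(E)/r$.

Let $\mathcal G$ be the set of $(E,r)$ with $|E|\le1$ and $Y\ge L^{10}$. We claim that
\begin{equation}\label{good}
\Q(\mathcal G\text{ holds and }B\le L^2)=1-o(1).
\end{equation}
First, $\Q(|E|>1)\ll y+o(1)$. Next, $Y<L^{10}$ implies $b(E)\le2L^{10}/y$, so this event has probability $O(L^{10}/(ny))=o(1)$ on $\{|E|\le1\}$. Finally,
$$B\le\frac2{b(E)}\sum_a\big((\lambda_a-E)^2+n^{-4}\big)^{-1/2},$$
so $\E_\Q B1_{|E|\le1}\ll L$. This proves \eqref{good}.

\subsection{The loop equations}

Fix $(E,r)\in\mathcal G$, and put $\xi_a:=v_a/r$. For a function $F$ of the $x_a$ and non-real $z$, set
$$\mathcal D_zF:=-\sum_a\frac{\partial F/\partial x_a}{x_a-z},\qquad
T_zF:=\Big(S_0(z)^2+\big(\tfrac2\beta-1\big)S_0'(z)\Big)F+\tfrac2\beta\mathcal D_zF.$$
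Observe that $\mathcal D_zS_0(u)=\sum_a(x_a-z)^{-1}(x_a-u)^{-2}=D_zS(u)$. Lemma \ref{rates}(c) gives
$$\E\,T_zF=-\frac2\beta\,\E\,F\sum_a\frac{\xi_a}{x_a-z}.$$

We combine three such identities so that only differences of the $\xi_a$ remain. Fix a non-real $w$, and let $\omega:=iY$. Put
$$\psi_1(x):=\frac1{x-w}-\frac1{x-\omega},\qquad \psi_2(x):=\frac1{x-\omega}-\frac1{x-\bar\omega},$$
and $\sigma_j:=\sum_a\psi_j(x_a)$. Then $\sigma_1=S_0(w)-m$ and $\sigma_2=m-\bar m$, and
\begin{multline}\label{three}
\E\big[(T_w-T_\omega)(\sigma_2F)-(T_\omega-T_{\bar\omega})(\sigma_1F)\big]\\
=-\frac2\beta\,\E\,F\sum_{a,c}(\xi_a-\xi_c)\psi_1(x_a)\psi_2(x_c).
\end{multline}

Let $\Phi=\varphi(S(w_1),\dots,S(w_p))$, where the $w_j$ are fixed and $\varphi$ is smooth, with $|\varphi(z)|\ll1+|z|^2$ and $|\nabla\varphi(z)|\ll1+|z|$. Write $\theta:=\vartheta(B/L^2)$, with $\vartheta$ as in Lemma \ref{rates}(e). We take
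$$F:=\frac{\Phi\,\theta^4\,\chi(L(\Im\,m-1))}{\sigma_2},$$
and integrate \eqref{three} over $\mathcal G$ against $\frac{c_n}{\pi n}\,dE\,dr$. On the support of $F$ we have $\Im\,m=1+O(1/L)$. We also have $|S(u)|\ll B\ll L^2$ for fixed $u$, and hence $|\Phi|\ll L^4$.

Consider first the right-hand side. Both $\psi_1$ and $\psi_2$ obey
$$|\psi_j(x)|\ll(1+x^2)^{-1/2}\,\frac Y{Y+|x|}.$$
Bound $|\xi_a-\xi_c|$ by the sum of $|\xi_{j+1}-\xi_j|$ over $\min(a,c)\le j<\max(a,c)$. For such $j$ we have $|x_j|\le\max(|x_a|,|x_c|)$. So the double sum is
$$\ll\frac{B^2}r\sum_j|v_{j+1}-v_j|\,\frac y{y+|\lambda_j-E|}.$$
The integral of $c_n\chi\,dr/r$ is $O(1)$, and the integral of the last factor over $|E|\le1$ is $O(yL)$. By \eqref{TV}, the right-hand side of \eqref{three} therefore contributes
$$O\big(L^9\,(y/n)\,n^2L^{-38}\big)=o(1).$$

On the left-hand side, the terms containing no derivative combine according to
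$$S_0(w)^2-m^2-(m^2-\bar m^2)\frac{\sigma_1}{\sigma_2}=S(w)^2+(\Im\,m)^2.$$
For $z,z'\in\{\omega,\bar\omega\}$ and fixed $u$, we have
\begin{gather*}
|S_0'(z)|+|\mathcal D_wS_0(z)|+|\mathcal D_zS_0(z')|\ll1/Y,\\
|\mathcal D_zS_0(u)|+|\mathcal D_zB|\ll L^2/Y,\qquad |\mathcal D_wB|\ll|S(i)|.
\end{gather*}
These follow from $\sum_a|x_a-z|^{-2}=\Im\,m/Y$ and $\sum_a(1+x_a^2)^{-1}=\Im\,S(i)$.

It follows that every term involving $S_0'(z)$, $\mathcal D_z$, or a derivative of $m$ is $O(L^7/Y)=O(L^{-3})$. These terms are supported where $1\le\Im\,m\le1+1/L$, a set of mass $O(1)$ for our measure. The term containing $\mathcal D_w\theta$ is $O(\theta^3|\Phi||S(i)|/L^2)$ times the density of $\Q$. We conclude that
\begin{multline}\label{approx}
\E_\Q1_{\mathcal G}\theta^4\Big[\Big(S(w)^2+1+\big(\tfrac2\beta-1\big)S'(w)\Big)\Phi+\tfrac2\beta D_w\Phi\Big]\\
=o(1)+O(1/L)\,\E_\Q1_{\mathcal G}\theta^3|\Phi|\,(1+|S(i)|).
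\end{multline}

\subsection{Passage to the limit}

As in \cite{BMP,BH}, the loop equations supply their own moment bounds. Write $z:=S(i)$, and note that $|S'(i)|$ and $|D_iS(\pm i)|$ are at most $|z|$. Taking $w=i$ and $\Phi=\bar z^2$ in \eqref{approx} gives
$$\E_\Q1_{\mathcal G}(\theta|z|)^4\ll1+\E_\Q1_{\mathcal G}(\theta|z|)^3.$$
So the left-hand side is bounded. By \eqref{good}, $S(i)$ is tight under $\Q$.

Along a subsequence, $S$ therefore converges in law, locally uniformly, to a particle-generated Nevanlinna function, and its poles converge vaguely. Denote the limit again by $S$. It satisfies \eqref{loop} whenever $\Phi$ is smooth and vanishes for large $|z|$.

Now take $w=i$ and $\Phi=\bar z^2|z|^{2p}\vartheta(|z|^2/K^2)^{2p+4}$, where $K\ge1$. With $V:=|z|\vartheta(|z|^2/K^2)$, equation \eqref{loop} gives
$$\E V^{2p+4}\ll_p1+\E V^{2p+3},$$
uniformly in $K$. Hence all moments of $z$ are finite. By dominated convergence, \eqref{loop} extends to polynomial $\Phi$. Theorem \ref{BH} now shows that, under $\Q$, the process $\sum_a\delta_{x_a}$ converges in law to $\Sine_\beta$.

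It remains to return to averages over the index. Fix $K>0$, and put
$$W_a:=\frac{c_n}K\iint_{\mathcal G}\chi(L(b(E)/r-1))\,1_{0\le r(\lambda_a-E)\le K}\,dE\,dr.$$
For any numbers $F_a$ depending on $\lambda$,
\begin{equation}\label{weights}
\frac1n\sum_aW_aF_a=\E_\Q\Big(1_{\mathcal G}\,\frac\pi K\sum_{a:\,0\le x_a\le K}F_a\ \Big|\ \lambda\Big).
\end{equation}

In the integral defining $W_a$ we have $|E-\lambda_a|\le Ky/L^{10}$, so $r$ and $b(E)$ are both $(1+o(1))b(\lambda_a)$. Hence $W_a\le1+o(1)$ for all $a$. Moreover, $W_a=1+o(1)$ when $|\lambda_a|\le1/2$ and $yb(\lambda_a)\ge2L^{10}$. An interval of length $y$ containing $\lambda_a$ contains $O(yb(\lambda_a))$ eigenvalues. So the second condition fails for only $O(L^{10}/y)=o(n)$ eigenvalues in $[-1/2,1/2]$. Thus
$$\E\,\frac1n\sum_a|W_a-1|=o(1).$$

Taking $F_a=1$ in \eqref{weights}, we see that the mean of $1_{\mathcal G}\#\{a:0\le x_a\le K\}$ tends to $K/\pi$. This is the mean of its limit in law, so these counts are uniformly integrable. For $F$ as in Definition \ref{def:univ}, it follows that
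$$\limsup_{n\to\infty}\E\Big|\frac1n\sum_aF_a-F_\beta\Big|\le\E\Big|\frac\pi K\sum_{x\in\Sine_\beta\cap[0,K]}(F_x-F_\beta)\Big|.$$
The right-hand side tends to zero as $K\to\infty$, by the ergodic theorem. This proves Proposition \ref{dbm}.

\section{Correcting a perturbation by a commutator}\label{trans-sec}

We return to the units of \eqref{model}. In this section and the next we assume
\begin{equation}\label{params}
n^{-1}\le s\le1,\qquad n^{-1/10}\le\eta\le1/L,\qquad \dim H^\perp\le\eta^8n^2,
\end{equation}
and we set $\alpha:=\eta^{-6}(sn)^{-1/2}$. Define
$$\rho_a:=\min\big\{|P_{H^\perp}(e_a-[A,M_t])|:\ A\in\mathcal A,\ |A|\le\alpha\big\}\le1.$$

\begin{lemma}[Most directions can be corrected]\label{trans}
With overwhelming probability, $\rho_a\le\eta$ for all but at most $\eta n$ indices $a$. In particular, $\sum_a\E\rho_a^2\ll\eta n$.
\end{lemma}

\begin{proof}
Condition on $(Z,H)$. Let $\mathcal S$ be the set of $\nu\in H^\perp$ with $|\nu|\le4\sqrt n/\eta$ such that at least $c_1\eta^6n^2$ pairs of eigenvalues of $\nu$ differ by at least $\eta/8$. Here $c_1>0$ is a small absolute constant. We show that a failure of the lemma produces $\nu\in\mathcal S$ with
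\begin{equation}\label{commute}
|[\nu,M_t]|\le4\eta^5\sqrt s\,n,
\end{equation}
and then that such a $\nu$ is very unlikely to exist.

Suppose that $\rho_a>\eta$ for more than $\eta n$ indices. Among them choose a set $I$ of size $N\ge\eta n/2$ with no two consecutive elements. By the minimax theorem,
$$\rho_a=\max_{\nu\in H^\perp,\ |\nu|\le1}\big(\langle\nu,e_a\rangle-\alpha|[\nu,M_t]|\big).$$
So for each $a\in I$ there is $\nu_a\in H^\perp$ with $|\nu_a|\le1$, $\langle\nu_a,e_a\rangle\ge\eta$ and $\alpha|[\nu_a,M_t]|\le1$.

Put $\nu:=\sum_{a\in I}\epsilon_a\nu_a$ and $T:=\sum_{a\in I}\epsilon_ae_a$, with signs $\epsilon_a=\pm1$. Averaging over the signs, we find a choice for which
$$\langle\nu,T\rangle-\frac\eta4\big(|\nu|^2+\alpha^2|[\nu,M_t]|^2\big)\ge\frac{\eta N}2.$$
Since $\langle\nu,T\rangle\le|\nu|\sqrt N$, both $|\nu|$ and $\alpha|[\nu,M_t]|$ are at most $4\sqrt n/\eta$. This gives \eqref{commute}. We also have $\langle\nu,T\rangle\ge\eta N/2$.

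Next we check that $\nu\in\mathcal S$. The $e_a$ with $a\in I$ act on mutually orthogonal planes. Hence $T$ has trace zero, $\|T\|\le1$, and trace norm $\sqrt2N$. Suppose that all but $r\le n/2$ eigenvalues of $\nu$ lie within $\eta/8$ of a real number $x$. Then $|x|\ll1/\eta$, and $\nu-x=\nu'+\nu''$, where $\|\nu'\|\le\eta/8$, $\operatorname{rank}\nu''\le r$ and $|\nu''|\ll\sqrt n/\eta$. Therefore
$$\frac{\eta N}2\le\langle\nu-x,T\rangle\le\frac{\eta N}4+O\Big(\frac{\sqrt{rn}}\eta\Big),$$
which forces $r\gg\eta^6n$. Letting $x$ run over the eigenvalues of $\nu$, we obtain $\nu\in\mathcal S$.

Now fix $\nu\in\mathcal S$. Working in an eigenbasis of $\nu$, we see that $|[\nu,X]|\ge\eta|X|/8$ for all $X$ in a subspace of $\HH$ of dimension at least $c_1\eta^6n^2$. By \eqref{params}, its intersection with $H$ has dimension $N'\gg\eta^6n^2$. Condition on $G$ and on the component of $G'$ orthogonal to this intersection. The event
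$$|[\nu,M_t]|\le5\eta^5\sqrt s\,n$$
confines the remaining component of $G'$ to a set of diameter $O(\eta^4n)$. Its probability is thus at most $O(\eta^4n/\sqrt{N'})^{N'}\le e^{-N'}$.

The set $\mathcal S$ contains a $\frac1{2n}$-net of size $\exp(O(\eta^8n^2L))=\exp(o(\eta^6n^2))$. If $\|M_t\|\le n$, passing to the nearest point of the net changes $|[\nu,M_t]|$ by at most $1\le\eta^5\sqrt s\,n$. The union bound completes the proof.
\end{proof}

\section{Upper bound on the expansion of gaps}\label{exp-sec}

The trivial bound $h_a\le1/t$ can now be improved for most $a$.

\begin{proposition}\label{expand}
Assume \eqref{params}, and put $Q:=\Lambda\eta^{-6}s^{-1/2}$. Then
$$\frac1n\sum_a\E(h_a)_+\ll\frac\eta t+Q^2\Big(\frac1s+\frac1{\sqrt t}\Big).$$
Consequently, for $n^{-10}\le t'\le s^2$,
\begin{equation}\label{integrated}
\int_{n^{-10}}^{t'}\frac1n\sum_a\E(h_a)_+\,dt\ll\eta L+Q^2\sqrt{t'}.
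\end{equation}
\end{proposition}

\begin{proof}
We integrate by parts along the rotation supplied by Lemma \ref{trans}. To avoid differentiating that rotation, we choose it from a noisy copy of the eigenvectors.

Let $\sigma:=\sqrt t$ and $O':=O+\sqrt{\sigma/n}\,\Omega$. Here $\Omega$ is an independent real ($\beta=1$) or complex ($\beta=2$) $n\times n$ matrix whose real coordinates are independent standard Gaussians. Then $\|O'-O\|\ll\sqrt\sigma$ in every $L^p$. Let $\E'$ denote expectation conditioned on $(Z,H,\lambda,O')$. Under this conditioning, $O$ has density proportional to $e^{-V}$ with respect to Haar measure, where
$$V(O):=U(O\lambda O^*)-\frac n\sigma\,\Re\tr(O^*O').$$

Fix $a$, and write $e:=e_a$. Define $e'$ and $M'$ by replacing $O$ with $O'$ in the formulas for $e$ and $M_t=O\lambda O^*$. Choose $A\in\mathcal A$ with $|A|\le\alpha$ to minimize $|P_{H^\perp}(e'-[A,M'])|$, as a measurable function of $(Z,H,\lambda,O')$. Put $w:=e-[A,M_t]$. Comparing the two minimization problems gives
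$$|P_{H^\perp}w|\le\rho_a+2|e-e'|+4\alpha\|M_t-M'\|.$$
Since $\alpha\Lambda\sqrt n=Q\ge1$, we obtain
\begin{equation}\label{w}
\E|P_{H^\perp}w|^2\ll\E\rho_a^2+\sigma Q^2,\qquad\E|w|^2\ll Q^2.
\end{equation}

Let $\partial$ be the derivative along the flow $O\mapsto e^{\tau A}O$, with $A$ held fixed. This flow preserves Haar measure, so $\E'(F\,\partial V)=\E'\partial F$ for every smooth $F$. Put $X:=\langle\nabla U,e\rangle$. From $X^2\ge2X\,\partial V-(\partial V)^2$ we get
$$\E'X^2\ge\E'(2\partial X-\partial^2V).$$
Since $\partial M_t=[A,M_t]$ and $\partial e=[A,e]$, we have
\begin{align*}
\partial X&=\nabla^2U([A,M_t],e)+\langle\nabla U,[A,e]\rangle,\\
\partial^2V&=\nabla^2U([A,M_t],[A,M_t])+\langle\nabla U,[A,[A,M_t]]\rangle-\frac n\sigma\Re\tr(O^*A^2O').
\end{align*}
Substituting into Lemma \ref{rates}(b) yields
$$h_a\le\E\Big(\nabla^2U(w,w)+\big|\langle\nabla U,[A,[A,M_t]]-2[A,e]\rangle\big|+\frac{n\alpha^2}\sigma\|O'\|\ \Big|\ \lambda\Big).$$
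The right-hand side is non-negative, so it also bounds $(h_a)_+$.

By \eqref{U} and \eqref{w}, the first term has expectation
$$O\Big(\frac{\E\rho_a^2+\sigma Q^2}t+\frac{Q^2}s\Big).$$
In the second term, the matrix paired with $\nabla U$ has trace norm at most $4\alpha^2\|M_t\|+4\alpha$. By \eqref{U}, $\|\nabla U\|\ll\sqrt{n/t}$ in $L^2$. So this term has expectation $O(Q^2/\sqrt t)$. The third term has expectation $O(Q^2/\sigma)$.

Averaging over $a$ and applying Lemma \ref{trans} proves the first claim. The second follows by integration.
\end{proof}

\section{Proof of the main theorem}\label{main-sec}

We take $C_0:=1300$ and $c_0$ sufficiently small. Set
$$t_0:=n^{-10},\qquad t_1:=\Lambda^{40}/n,\qquad t_2:=\Lambda^{-56},\qquad g_*:=\Lambda^{-58}n^{-1/2},$$
so that $t_0<t_1<t_2$.

Each of the hypotheses (ii) and (iii) provides a matrix $Z+\sqrt s\,P_HG'$ within $o(1)$ of $M$ in total variation. By (i), $\|Z\|=O(\Lambda\sqrt n)$ asymptotically almost surely. Replacing $Z$ by zero on the exceptional event puts us in the setting of \eqref{model}. Definition \ref{def:univ} and Lemma \ref{size} below are both stable under changes of $o(1)$ in total variation. We may therefore use the two approximations in turn.

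\begin{lemma}[Size of the gaps]\label{size}
For $t\in\{0,t_1\}$, the expected number of gaps of $M+\sqrt t\,G$ that lie outside $[g_*,\Lambda^{100}n^{-1/2}]$ is $o(n)$.
\end{lemma}

\begin{proof}
Large gaps are rare because the gaps sum to $O(\Lambda\sqrt n)$. For small gaps we use the approximation from (ii).

Cover an interval of length $O(\Lambda\sqrt n)$ by $O(\Lambda\sqrt n/g_*)$ intervals of length $6g_*$, so that every subinterval of length $3g_*$ lies in one of them. By Theorem \ref{minami}, the expected number of gaps of $M_{t_2}$ smaller than $3g_*$ is at most
$$O\Big(\frac{\Lambda\sqrt n}{g_*}\cdot\frac{ng_*^2}{t_2}\Big)+o(1)=O(n/\Lambda).$$

Let $\phi(g):=\min(1,\log_+(g/g_*))$, so that $0\le g\phi'(g)\le1$. We have just shown that $\frac1n\sum_a\E\phi(g_a)=1-o(1)$ at time $t_2$. By Lemma \ref{rates}(a),
$$\frac d{dt}\,\frac1n\sum_a\E\phi(g_a)\le\frac1{2n}\sum_a\E(h_a)_+.$$
Apply \eqref{integrated} with $s=1/\Lambda$, $\eta=L^{-2}$ and $t'=t_2$. The integral of the right-hand side over $[t_0,t_2]$ is
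$$O(L^{-1}+\Lambda^3L^{24}\Lambda^{-28})=o(1).$$
Hence $\frac1n\sum_a\E\phi(g_a)=1-o(1)$ for every $t\in[t_0,t_2]$. Weyl's inequality extends this to $t=0$, since $\sqrt{t_0n}=o(g_*)$.
\end{proof}

We now use the approximation from (iii), with $s=n^{-1/4}$ and $\eta=\Lambda^{-161}$. The conditions \eqref{params} hold, and \eqref{integrated} gives
$$\int_{t_0}^{t_1}\frac1n\sum_a\E(h_a)_+\,dt\ll\Lambda^{-160}+\Lambda^{O(1)}n^{-1/4}\ll\Lambda^{-160}.$$
Put $\gamma:=\Lambda^{100}n^{-1/2}$ and $g_0:=g_*/\Lambda$. Lemma \ref{rates}(e) turns this one-sided estimate into a two-sided one:
\begin{equation}\label{twosided}
\int_{t_0}^{t_1}\frac1n\,\E\sum_a\vartheta(g_a/\gamma)\,g_a|h_a|\,dt\ll\gamma\Lambda^{-160}+\frac{t_1}\gamma\ll\frac{g_0}\Lambda.
\end{equation}

It suffices to verify Definition \ref{def:univ} for
$$F(r_1,\dots,r_k)=\varphi(\log r_1,\dots,\log r_k),$$
with $\varphi$ smooth and compactly supported. Indeed, the limiting law of the gap ratios is a probability measure on $(0,\infty)^k$, so the general case follows by approximation.

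Define a regularized logarithm by
$$\ell(g):=\log\Big(g_0+\int_0^g\vartheta(x/\gamma)\,dx\Big).$$
Then $0\le\ell'(g)\le\vartheta(g/\gamma)/g_0$, and $\ell(g)=\log g+O(1/\Lambda)$ for $g\in[g_*,\gamma]$. Consider the Lipschitz function of the gaps
$$\Psi:=\Big|\frac1n\sum_{a=1}^{n-k-1}\varphi\big(\ell(g_{a+1})-\ell(g_a),\dots,\ell(g_{a+k})-\ell(g_a)\big)-F_\beta\Big|.$$
It satisfies
$$\Big|\frac{\partial\Psi}{\partial g_a}\Big|\ll\frac{\vartheta(g_a/\gamma)}{ng_0}.$$
By Lemma \ref{rates}(a) and \eqref{twosided}, $\E\Psi$ changes by $O(1/\Lambda)$ between times $t_0$ and $t_1$. By Weyl's inequality, it changes by $O(\sqrt{t_0n}/g_0)=o(1)$ between times $0$ and $t_0$.

At times $0$ and $t_1$, Lemma \ref{size} shows that
$$\E\Psi=\E\Big|\frac1n\sum_aF_a-F_\beta\Big|+o(1).$$
At time $t_1$ this is $o(1)$, by Proposition \ref{dbm}. It is therefore $o(1)$ at time $0$, and Theorem \ref{main} follows.

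\section{Polytopes and general bases}\label{app-sec}

In both applications we take $\Lambda:=n^{c_0}$. Decreasing $c_0$ if necessary, we may assume $C_0c_0\le1/20$. Set $c:=c_0/10$. Conditions (ii) and (iii) then follow from the statement
\begin{equation}\label{enough}
M\text{ has corank at most }n^{2+2c}\sqrt s\text{ at scale }s,\quad\text{for }s\in\{1/\Lambda,\ n^{-1/4}\}.
\end{equation}

\subsection{Proof of Theorem \ref{poly}}

For an isotropic log-concave vector $X$ in $\R^d$ and any norm, one has $\E\|X\|\ll(\log d)^{O(1)}\E\|G\|$, where $G$ is standard Gaussian. This is the theorem of Eldan and Lehec \cite{EL}, combined with the polylogarithmic thin-shell bound of Klartag and Lehec \cite{KL}. With Gaussian comparison it gives $\E\|M\|\ll n^{1/2+c}$, and hence condition (i).

To prove \eqref{enough}, we observe $M$ through Gaussian noise and then reveal the constraints that are nearly tight. The first step is a single step of Eldan's stochastic localization \cite{Eld}. The second resembles the freezing of constraints by Lovett and Meka \cite{LM}.

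Write $K=\{X:\ell_j(X)\ge0\text{ for all }j\}$, with one affine function $\ell_j$ for each facet, normalized so that $|\nabla\ell_j|=1$. Put $\Theta:=M+\sqrt s\,G$ and $\delta:=\sqrt s\,L$. Given $\Theta$, the law of $M$ is the Gaussian law with mean $\Theta$ and covariance $s$, conditioned on $K$.

Conditioning on a convex set preserves Gaussian concentration \cite{Led}. So with overwhelming probability,
$$|\ell_j(M)-\E(\ell_j(M)\mid\Theta)|\le\delta\qquad\text{for all }j.$$
Let $J:=\{j:\E(\ell_j(M)\mid\Theta)\le2\delta\}$. With overwhelming probability,
\begin{equation}\label{slack}
\ell_j(M)\le3\delta\ \text{ for }j\in J,\qquad\ell_j(M)\ge\delta\ \text{ for }j\notin J.
\end{equation}
Each $\ell_j(M)$ is log-concave with variance at least $n^{-c}$, so its density is $O(n^{c/2})$. Hence $\E|J|\ll n^{2+3c/2}\delta$, and $|J|\le n^{2+2c}\sqrt s$ asymptotically almost surely.

Let $H$ be the orthogonal complement of $\{\nabla\ell_j:j\in J\}$, and put $Z:=\Theta+P_{H^\perp}(M-\Theta)$. Let $\mu$ be the Gaussian measure on $Z+H$ with mean $Z$ and covariance $sP_H$. Given $(\Theta,Z)$, the law of $M$ is $\mu$ conditioned on $K$. It remains to show that $\mu(K)=1-o(1)$ asymptotically almost surely.

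Let $K'$ be the set of points of $K\cap(Z+H)$ at which $\ell_j\ge\delta$ for all $j\notin J$. The $\ell_j$ with $j\in J$ are constant on $Z+H$. So the $\delta$-neighbourhood of $K'$ in $Z+H$ lies in $K$. By \eqref{slack}, $\mu(K')\ge\frac23\mu(K)$ asymptotically almost surely.

Let $\mathcal N$ be the standard normal distribution function, and write $\mu(K')=\mathcal N(x)$. The Gaussian isoperimetric inequality \cite{Led} gives $\mu(K)\ge\mathcal N(x+L)$. The ratio $\mathcal N(x+L)/\mathcal N(x)$ decreases in $x$, and exceeds $3/2$ at $x=0$. Therefore $x>0$, and $\mu(K)\ge\mathcal N(L)=1-o(1)$.

On the unlikely event that $J$ is too large, replace $(Z,H)$ by $(0,\HH)$. This proves \eqref{enough}, and Theorem \ref{main} applies.

\subsection{Proof of Theorem \ref{basis}}

For every orthonormal basis of $\HH$ one has $\sum_jB_j^2=(\beta n/2+1-\beta/2)I$. Symmetrization and the matrix Khintchine inequality \cite{Tro} give
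$$\E\Big\|\sum_j\zeta_jB_j\Big\|\ll\sqrt{nL}\;\E\max_j|\zeta_j|\ll\sqrt n\,L^{O(1)}.$$
This implies condition (i).

Let $\delta:=\sqrt s\,L$. Let $p_j$ be a version of the density of $\zeta_j$ with total variation $O(1)$, and put $q_j(x):=\inf_{|y|\le\delta}p_j(x+y)$. Then $\int q_j\ge1-O(\delta)$. Let $\mu$ be the centred Gaussian law of variance $s$, conditioned on $[-\delta,\delta]$. Then $q_j*\mu\le p_j$.

Thus each $\zeta_j$ can be sampled, independently, in one of two ways. With probability $1-O(\delta)$ it is the sum of two independent variables, one of which has law $\mu$. Otherwise it is drawn from a residual law. Let $H$ be the span of the $B_j$ for which the first alternative occurs. Its codimension has mean $O(n^2\delta)$. Replacing every copy of $\mu$ by an unconditioned Gaussian changes the joint law by $O(n^2e^{-L^2/2})$ in total variation. This proves \eqref{enough}, and Theorem \ref{main} applies.

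\begin{thebibliography}{99}

\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, S. Sodin, Matrix regularizing effects of Gaussian perturbations, \emph{Commun. Contemp. Math.} \textbf{19} (2017).

\bibitem{AEK} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, \emph{Probab. Theory Related Fields} \textbf{173} (2019).

\bibitem{AS} T. Assiotis, K. Suzuki, $\Sine_\beta$ is tail trivial, arXiv:2610.10849.

\bibitem{BX} Z. Bao, X. Xu, Extreme eigenvalues of log-concave ensemble, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} (2025).

\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} \textbf{390} (2022).

\bibitem{Che} Z. Che, Universality of random matrices with correlated entries, arXiv:1604.05709.

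\bibitem{CL} G. Chen, X. Lyu, Tracy--Widom law for sample covariance matrices under quadratic form concentration, arXiv:2610.41416.

\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} \textbf{23} (2013).

\bibitem{EL} R. Eldan, J. Lehec, Bounding the norm of a log-concave vector via thin-shell estimates, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger, D. Schr\"oder, Random matrices with slow correlation decay, arXiv:1705.10661.

\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, Universality of random matrices and local relaxation flow, \emph{Invent. Math.} \textbf{185} (2011).

\bibitem{FG} A. Figalli, A. Guionnet, Universality in several-matrix models via approximate transport maps, \emph{Acta Math.} \textbf{217} (2016).

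\bibitem{GHW} A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

\bibitem{Joh} K. Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, \emph{Comm. Math. Phys.} \textbf{215} (2001).

\bibitem{KM} Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, \emph{Math. Ann.} \textbf{354} (2012).

\bibitem{KL} B. Klartag, J. Lehec, Bourgain's slicing problem and KLS isoperimetry up to polylog, \emph{Geom. Funct. Anal.} \textbf{32} (2022).

\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, \emph{Adv. Math.} \textbf{346} (2019).

\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

\bibitem{LM} S. Lovett, R. Meka, Constructive discrepancy minimization by walking on the edges, \emph{SIAM J. Comput.} \textbf{44} (2015).

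\bibitem{TVbulk} T. Tao, V. Vu, Random matrices: Universality of local eigenvalue statistics, \emph{Acta Math.} \textbf{206} (2011).

\bibitem{TVedge} T. Tao, V. Vu, Random matrices: Universality of local eigenvalue statistics up to the edge, \emph{Comm. Math. Phys.} \textbf{298} (2010).

\bibitem{Tro} J. Tropp, An introduction to matrix concentration inequalities, \emph{Found. Trends Mach. Learn.} \textbf{8} (2015).

\end{thebibliography}

\end{document}
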